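\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Y}{\mathbb Y}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fm}{\mathfrak m}
\newcommand{\na}{\nabla}
\newcommand{\ve}{\varepsilon}
\newcommand{\imu}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\lo}{\mathrm{lo}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Regularization rates and blow-up for the stochastic Zakharov system]
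{Rates of regularization by noise and finite time blow-up for the
energy-critical stochastic Zakharov system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the four-dimensional stochastic Zakharov system in the energy
space. First, we show that under non-conservative noise of strength $c$ a
solution fails to scatter with probability at most $c^{-2+o(1)}$, and we find
the optimal tail exponents for the nonlinear part of the wave. Second, we prove
finite time blow-up for all radial data with energy below and wave mass above
that of the ground state. This holds for the deterministic system and, with high
probability, under weak conservative noise. Third, we show that the regularization
estimates are uniform below the wave mass of the ground state and not above it.
The proofs use a cancellation in the real part of the wave, a polynomial growth
bound for the Schr\"odinger flow, and a virial inequality at all small radii.
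\end{abstract}

\maketitle

\section{Introduction and main results}

We study the stochastic Zakharov system
\begin{equation}\label{eq:Z}
\left\{\begin{aligned}
 \imu\dd X+\Delta X\dd t&=\Re(Y)X\dd t-\imu\mu X\dd t+\imu X\dd W_1,\\
 \imu\dd Y+|\na|Y\dd t&=-|\na||X|^2\dd t+\dd W_2
\end{aligned}\right.
\end{equation}
on $\R^4$, with deterministic data $(X_0,Y_0)\in H^1\times L^2$. The noise is given by
\[
 W_1=\sum_k\imu\phi_k\beta_k,\qquad W_2=\sum_k\imu\psi_k\tilde\beta_k,\qquad
 \mu=\frac12\sum_k|\phi_k|^2,
\]
with independent real Brownian motions $\beta_k,\tilde\beta_k$. The energy is
\[
 e_Z(X,Y)=\int\frac12|\na X|^2+\frac14|Y|^2+\frac12\Re(Y)|X|^2\dd x,
\]
and the ground state is $(W,-W^2)$, where $W=(1+|x|^2/8)^{-1}$. We set
$B_*:=\|W^2\|_{L^2}$, so that $e_Z(W,-W^2)=B_*^2/4$ and the sharp Sobolev
inequality reads $B_*\|f\|_{L^4}^2\le\|\na f\|_{L^2}^2$.

We treat the two kinds of noise considered by Herr, R\"ockner, Spitz and Zhang
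\cite{HRSZ}.

\medskip
\noindent{\bf Hypothesis (C)} (conservative noise). The functions $\phi_k,\psi_k$ are
real valued, and
\[
 \fs^2:=\sum_k\big(\|\phi_k\|_{H^4}^2+\|\psi_k\|_{H^2}^2\big)<\infty,\qquad
 \sum_{j=1}^4\sum_k\int\sup_{y\perp\mathbf e_j}|\na\phi_k(r\mathbf e_j+y)|\dd r<\infty.
\]
The deterministic system is the case $\fs=0$.

\medskip
\noindent{\bf Hypothesis (N)} (non-conservative noise). We have $W_2=0$ and
$W_1=\imu\phi\beta$, with one Brownian motion $\beta$ and a constant
$\phi\in\mathbb C$ such that $c:=|\Im\phi|>0$.

\medskip
In both cases $\tau^*$ denotes the maximal existence time. Under (N), the functions
$z=e^{(|\phi|^2-\phi^2)t/2-W_1}X$ and $v=Y$ solve
\begin{equation}\label{eq:R}
 (\imu\partial_t+\Delta)z=\Re(v)z,\qquad
 (\imu\partial_t+|\na|)v=-h|\na||z|^2,
\end{equation}
where $h(t)=e^{-2\Im\phi\,\beta(t)-2c^2t}$ and $|X|^2=h|z|^2$. We say that the
solution \emph{scatters} if $\tau^*=\infty$ and
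$(e^{-\imu t\Delta}z,e^{-\imu t|\na|}v)$ converges in $H^1\times L^2$ as
$t\to\infty$. By \cite[Theorem 1.4]{HRSZ}, for fixed data this happens with
probability tending to one as $c\to\infty$.

Our first result gives a rate, makes the estimate uniform in the data, and
provides an almost sure version. Define
\[
 \cR_c:=\sup_{t\ge0}\|Y(t)-e^{\imu t|\na|}Y_0\|_{L^2}
 \ \text{ if the solution scatters},\qquad \cR_c:=\infty\ \text{ otherwise}.
\]

\begin{theorem}[Rates of regularization by noise]\label{thm:rate}
Assume (N) and let $\ve>0$.
\begin{enumerate}
\item[(i)] For every $Y_0\in L^2$ there is $C=C(\ve,Y_0)$ such that for all
$X_0\in H^1$, $c\ge1$ and $\theta\in(-1,1]$,
\begin{equation}\label{eq:tail}
 \PP(\cR_c>c^\theta)\le C(1+\|X_0\|_{H^1}^2)\,c^{-1-\theta+\ve}.
\end{equation}
In particular,
\begin{equation}\label{eq:rate}
 \PP\big((X,Y)\text{ is global and scatters}\big)
 \ge1-C(1+\|X_0\|_{H^1}^2)\,c^{-2+\ve}.
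\end{equation}
If $\|Y_0\|_{L^2}\le B<B_*$, then $C$ depends only on $\ve$ and $B$.
\item[(ii)] There is $X_0\in H^1$ such that for every $Y_0\in L^2$ and every
$\theta\in(-1,1)$,
\[
 \PP(\cR_c>c^\theta)=c^{-1-\theta+o(1)}\qquad\text{as }c\to\infty.
\]
\item[(iii)] Almost every path of $\beta$ has the following property: for all data
in $H^1\times L^2$, the solution scatters for all sufficiently large $c$, and
$\cR_c=O(c^{-1+\ve})$.
\end{enumerate}
\end{theorem}

The second result exhibits an open set of radial data for which there is a
singularity to prevent. It complements \cite[Theorem 1.3]{HRSZ}, which concerns
data with energy below that of the ground state and $\|Y_0\|_{L^2}\le B_*$.

\begin{theorem}[Finite time blow-up]\label{thm:blow}
Let $(X_0,Y_0)\in H^1\times L^2$ be radial with
\begin{equation}\label{eq:above}
 e_Z(X_0,Y_0)<e_Z(W,-W^2),\qquad\|Y_0\|_{L^2}>B_*.
\end{equation}
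There are $T,C>0$, depending only on $(X_0,Y_0)$, such that for every $\lambda\ge1$
the solution with data $(\lambda X_0(\lambda\,\cdot),\lambda^2Y_0(\lambda\,\cdot))$
has the following properties.
\begin{enumerate}
\item[(i)] Without noise, $\tau^*\le T/\lambda$. Under (C) with radial
$\phi_k,\psi_k$,
\[
 \PP(\tau^*>T/\lambda)\le Ce^{-\lambda/(C\fs^2)}.
\]
\item[(ii)] Under (N), for each $L>0$ there is $C_L=C(L,X_0,Y_0)$ such that
\[
 \PP\Big(\tau^*>T/\lambda,\ \sup_{t\le T/\lambda}\|Y(t)\|_{L^2}\le L\Big)
 \le C_Le^{-\lambda/(C_Lc^2)}.
\]
\end{enumerate}
\end{theorem}

Together with the scattering theorem of \cite{GN21} and time reversal, part (i)
completes the radial Kenig--Merle dichotomy for the deterministic system. Below the
ground state energy, a radial solution either scatters in both time directions
or blows up in finite time in both. The two theorems also locate the threshold
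for uniform regularization.

\begin{corollary}[Threshold for uniformity]\label{cor:thr}
Assume (N), let $L>0$, and let $p_B(c)$ be the supremum of $\PP(\cR_c>L)$ over all
data with $\|X_0\|_{H^1}\le B$ and $\|Y_0\|_{L^2}\le B$. If $B<B_*$, then
$p_B(c)\le c^{-1+o(1)}$ as $c\to\infty$. If $B>B_*$, then $p_B(c)=1$ for every $c>0$.
\end{corollary}

\begin{remark}
The exponent in \eqref{eq:tail} is optimal for every $\theta<1$. We expect the
exponent $2$ in \eqref{eq:rate} to be optimal too, since $h$ reaches the level
$c^2$ with probability $c^{-2}$, and at this level data at frequency $c$ interact
strongly during the time $c^{-2}$. We do not prove this. In fact we do not know
whether blow-up has positive probability under (N). Theorem \ref{thm:blow}(ii) only
gives blow-up or a large wave norm, because the martingale part of the energy is
then not of lower order. The case $B=B_*$ of Corollary \ref{cor:thr} also remains open.
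\end{remark}

\subsection{Background and motivation}

\subsubsection{Deterministic Zakharov system}
The sharp local theory for $d\ge4$ is due to Candy, Herr and Nakanishi
\cite{CHN23}. Suppose that the energy is below that of the ground state. If
$\|Y_0\|_{L^2}<B_*$, solutions are global \cite{CHN21} and scatter. Scattering was proved
by Guo and Nakanishi \cite{GN21} for radial data and by Candy and Nakanishi
\cite{CN26} in general. For radial data satisfying \eqref{eq:above}, it was shown in
\cite{GN21} that the solution cannot be both global and bounded, which leaves
open the possibility of growth in infinite time. Krieger and Schmid \cite{KS24} constructed particular
blow-up solutions slightly above the threshold energy.

The alternative between blow-up and infinite time growth goes back to Merle
\cite{Me96} in dimensions two and three. Liu \cite{Li26} recently
excluded infinite time growth in those dimensions for radial data of negative energy,
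by following Merle's virial along a shrinking radius. This is the result closest
to Theorem \ref{thm:blow}, which treats the critical dimension, reaches the
threshold energy and allows noise.

\subsubsection{Noise regularization effects}
The damping effect of non-conservative noise was used for the nonlinear
Schr\"odinger equation (NLS) in \cite{BRZ17}, and for critical NLS in
\cite{SZZ25}. Spitz, Zhang and Zhao \cite{SZZ26} extended
\cite[Theorem 1.4]{HRSZ} to $d\ge4$ and to a large range of Sobolev exponents.
The theorems of \cite{HRSZ,SZZ26} assert convergence of the probability for fixed
data, without a rate. We stay in the four-dimensional energy space.
For blow-up of NLS with conservative noise we refer to \cite{DD05,MR26}. We are not
aware of an earlier blow-up result for a stochastic Zakharov system.

\subsection{Novelties of the present work}

\subsubsection{Regularization with a large wave}
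As in \cite{SZZ25,SZZ26}, we separate a short initial interval, of length about
$c^{-2}$, from the remaining times. If $h$ reaches the level $A$ on this interval,
it generates a wave $\rho$ of size about $A/c$ in $L^2$. An argument that keeps $\rho$ small
therefore cannot give a rate better than $c^{-1}$, see Theorem
\ref{thm:rate}(ii). However, only $\Re\rho$ acts on $z$, and on the short interval it has size about
$A/c^2$. Afterwards the potential does become large, and iterating
Strichartz estimates would lose more than the decay of $h$ can compensate. Instead we
combine the energy identity with conservation of mass to get polynomial growth, in
the spirit of Bourgain's bounds for time dependent potentials \cite{Bo99}.

\subsubsection{A virial inequality at all radii}
We add a lower order multiplier to Merle's virial, so that its derivative controls
the whole energy norm. This is a local variant of the functionals in
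\cite{GNW13,GN21}. We integrate in time at every dyadic radius and only then choose
the radius in terms of the solution. Merle, Rapha\"el and Szeftel
\cite{MRS14} used such a choice to bound blow-up rates for NLS.

\subsection{Notation}
We write $f_\lambda=P_\lambda f$, $\lambda\in2^{\mathbb N_0}$, for the
inhomogeneous Littlewood--Paley pieces. The multipliers $P^{(t)}_{\le\nu}$ and
$C_{\le\nu}$ smoothly restrict $|\partial_t|$ and $|\imu\partial_t+\Delta|$ to size
$\lesssim\nu$. We set $\langle f,g\rangle=\Re\int f\bar g$, and $[g]_{\gamma,I}$
is the $\gamma$-H\"older seminorm on $I$. Throughout, $Y=n+\imu m$ with $n,m$ real.

\medskip
\noindent{\bf Organization.} Section \ref{sec:frame} collects the known estimates
that we use and justifies the energy identities. Theorem \ref{thm:rate} is
proved in Section \ref{sec:reg}. Theorem \ref{thm:blow} and Corollary
\ref{cor:thr} are proved in Section \ref{sec:blow}.

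\section{Functional framework}\label{sec:frame}

\subsection{Function spaces and known estimates}
For $0\le s<1$, the norms of the spaces $S^s$, $N^s$ and $\Y$ from
\cite{CHN21,CHN23,HRSZ} are the $\ell^2$-sums in $\lambda$ of, respectively,
\begin{gather*}
 \lambda^s\|u_\lambda\|_{L^\infty_tL^2_x\cap L^2_tL^4_x}
   +\lambda^{s-1}\|(\imu\partial_t+\Delta)u_\lambda\|_{L^2_{t,x}},\qquad
 \lambda^s\|C_{\le(\lambda/2^8)^2}F_\lambda\|_{L^2_tL^{4/3}_x}
   +\lambda^{s-1}\|F_\lambda\|_{L^2_{t,x}},\\
 \|v_\lambda\|_{L^\infty_tL^2_x}
 +\lambda^{-\frac14}\|(\lambda+|\partial_t|)^{\frac14}
    P^{(t)}_{\le(\lambda/2^8)^2}v_\lambda\|_{L^\infty_tL^2_x}
 +\lambda^{-\frac12}\|(\imu\partial_t+|\na|)v_\lambda\|_{L^2_{t,x}}.
\end{gather*}
On intervals we use restriction norms. The temporal multiplier in the last line
has a kernel of $L^1$-norm $O(\lambda^{1/2})$. Extending by free waves, we thus get
\begin{equation}\label{eq:Y}
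 \|v\|_{\Y(I)}\lesssim\|v\|_{L^\infty(I,H^{1/2})}
 +\|(\imu\partial_t+|\na|)v\|_{L^2(I,H^{-1/2})}.
\end{equation}

\begin{lemma}[\cite{CHN21,CHN23}]\label{lem:known}
Let $0\le s<1$, $Y_0\in L^2$, $V=e^{\imu t|\na|}Y_0$, and let $I$ be an interval.
\begin{enumerate}
\item[(a)] With all norms taken over $I$,
\[
 \|qu\|_{N^s}\lesssim\min\Big\{\|q\|_{L^\infty_tL^2_x}
 +\|(\imu\partial_t+|\na|)q\|_{L^2_tH^{-1}_x},\ \|q\|_{L^2_tH^1_x}\Big\}\|u\|_{S^s}.
\]
\item[(b)] There is $\Gamma=\Gamma(s,Y_0)$ such that for $t_0\in I$ the problem
$(\imu\partial_t+\Delta-\Re V)u=F$, $u(t_0)=f$, has a solution with
$\|u\|_{S^s(I)}\le\Gamma(\|f\|_{H^s}+\|F\|_{N^s(I)})$. If
$\|Y_0\|_{L^2}\le B<B_*$, then $\Gamma$ depends only on $s$ and $B$.
\item[(c)] Let $I=[t_1,t_2)$ with $t_2\le\infty$, and let $\|v-V\|_{\Y(I)}$ be
sufficiently small, independently of $I$. If
$u\in C(I,H^1)\cap L^2_{\rm loc}(I,L^4)$ solves
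$(\imu\partial_t+\Delta)u=\Re(v)u$, then $e^{-\imu t\Delta}u(t)$ converges in $H^1$
as $t\uparrow t_2$.
\end{enumerate}
\end{lemma}

Part (a) is \cite[Theorem 3.1]{CHN21} together with the first estimate in its proof. Parts
(b) and (c) are contained in \cite[Theorem 7.1]{CHN23}. Its proof uses a finite
covering of $\R$ determined by $Y_0$, so $\Gamma$ is independent of $I$ and $t_0$.
The uniformity in (b) is \cite[Theorem 6.1]{CHN21}.

\subsection{Local solutions}
We use the solutions constructed in \cite{HRSZ}, in Section 5 there under (C) and,
pathwise, in Section 7.3 there under (N). They belong to $C([0,\tau^*),H^1\times L^2)$.
They are radial if the data and the noise are, since the contraction maps preserve this
symmetry.

On compact intervals, $e^{-W_1}X$ under (C) and $z$ under (N) lie in the space $S^{1,1/4}$ of
\cite{HRSZ}. Its norm controls the low modulation part in
$L^\infty_tH^1_x\cap L^2_tW^{1,4}_x$ and the high modulation part in
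$L^2_tH^{7/4}_x$. Hence
\begin{equation}\label{eq:reg}
 X\in L^2_{\rm loc}([0,\tau^*),W^{1,8/3}).
\end{equation}
Since $W^{1,8/3}\subset L^8$, we have
$\|fg\|_{H^1}\lesssim\|f\|_{W^{1,8/3}}\|g\|_{W^{1,8/3}}$, and so
$|X|^2\in L^1_{\rm loc}([0,\tau^*),H^1)$.

Under (N), the local existence time depends only on a local H\"older norm of $h$,
the $H^1$-norm of the Schr\"odinger datum, and the constant in the linear estimate
for the free wave potential. By perturbation, this constant is locally bounded on
$L^2$. Therefore $(z,v)$ cannot converge in $H^1\times L^2$ as $t\uparrow\tau^*$ if
$\tau^*<\infty$.

\subsection{Energy identities}
Put $K(f,n)=\int|\na f|^2+n|f|^2$ and $E=2e_Z(X,Y)=K(X,n)+\frac12\|Y\|_{L^2}^2$.

\begin{lemma}\label{lem:energy}
Under (N), $\|z\|_{L^2}$ is constant and
\begin{equation}\label{eq:K}
 \frac{\mathrm d}{\mathrm dt}K(z,n)=-\langle m,|\na||z|^2\rangle,\qquad
 \dd E=-2\Im\phi\,\big(E-\tfrac12\|Y\|_{L^2}^2\big)\dd\beta.
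\end{equation}
Under (C), $\|X\|_{L^2}$ is constant and
\begin{equation}\label{eq:EC}
 \dd E=\sum_k\Big[\big(\|X\na\phi_k\|_{L^2}^2+\tfrac12\|\psi_k\|_{L^2}^2\big)\dd t
 +2\langle\na\phi_k,\Im(\bar X\na X)\rangle\dd\beta_k
 +\langle\psi_k,n+|X|^2\rangle\dd\tilde\beta_k\Big].
\end{equation}
\end{lemma}

\begin{proof}
Conservation of mass follows from the chain rule, or It\^o's formula, in
$H^1\subset L^2\subset H^{-1}$. For the energy, assume (C) first.

Let $Z$ be $H^1$ or $W^{1,8/3}$, and let $R_N=(N^2-\Delta)^{-1}$. By Sobolev's
embedding, $f\mapsto R_N(nf)$ has norm $O(\|n\|_{L^2})$ on $Z$, uniformly in $N\ge1$.
For $n\in C_c^\infty$ its norm is $O(N^{-2})$. Hence the norm tends to zero uniformly
for $n$ in compact subsets of $L^2$. After localization by stopping times, the operators
\[
 Q=Q_N(n):=N^2(N^2-\Delta+n)^{-1}=(1+R_Nn)^{-1}N^2R_N
\]
are therefore uniformly bounded on $Z$ for $N\ge N_0$, and they tend strongly to the
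identity. The same holds with $n$ replaced by $P_{\le j}n$, uniformly in $j$.

Consider the symmetric form
$K_N[f,g]=N^2\langle f-Qf,g\rangle=\langle(-\Delta+n)Qf,g\rangle$. The function
$(f,n)\mapsto\langle Q_N(P_{\le j}n)f,f\rangle$ is smooth on a neighborhood of the
path in $H^{-1}\times H^{-1}$, so It\^o's formula applies to it. The drift
$-\imu(-\Delta+n)X$ contributes only
$2\langle Q_N(P_{\le j}n)X,-\imu(P_{>j}n)X\rangle$, which vanishes as $j\to\infty$.
Using $\dd n=-|\na|m\dd t+\sum\psi_k\dd\tilde\beta_k$, we obtain
\begin{align*}
 \dd K_N[X,X]={}&-\langle m,|\na||QX|^2\rangle\dd t
 +\sum_k\Big(\langle\psi_k,|QX|^2\rangle\dd\tilde\beta_k
   -N^{-2}\langle Q\psi_kQX,\psi_kQX\rangle\dd t\Big)\\
 &+\sum_k\Big(2K_N[X,\imu\phi_kX]\dd\beta_k
   +\big(K_N[\phi_kX,\phi_kX]-K_N[X,\phi_k^2X]\big)\dd t\Big).
\end{align*}
Let $N\to\infty$ by dominated convergence, using \eqref{eq:reg} for the first term
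and strong convergence on $H^1$ for the others. Adding
\[
 \dd\tfrac12\|Y\|_{L^2}^2=\langle m,|\na||X|^2\rangle\dd t
 +\sum_k\big(\langle\psi_k,n\rangle\dd\tilde\beta_k+\tfrac12\|\psi_k\|_{L^2}^2\dd t\big)
\]
gives \eqref{eq:EC}. Under (N), the same argument without stochastic terms gives the
first identity in \eqref{eq:K}. Since $E=hK(z,n)+\frac12\|Y\|_{L^2}^2$, it follows
that $\dd E=K(z,n)\dd h$, which is the second.
\end{proof}

\section{Rates for GWP and scattering via regularization by noise}\label{sec:reg}

Fix $0<\delta\le1/100$ and put $s=1-\delta$, $\gamma=\frac12-\delta$. Let
$V=e^{\imu t|\na|}Y_0$ and $\rho=v-V$. We enlarge the constant $\Gamma$ of Lemma
\ref{lem:known} so that $\|Y_0\|_{L^2}\le\Gamma$ and
\begin{equation}\label{eq:coer}
 K(f,\Re V(t))\ge\Gamma^{-1}\|f\|_{H^1}^2-\Gamma\|f\|_{L^2}^2
 \qquad\text{for all }t\in\R,\ f\in H^1.
\end{equation}
This is possible because $P_{>N}V$ is small in $L^\infty_tL^2_x$ for large $N$,
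while $P_{\le N}V$ is bounded. If $\|Y_0\|_{L^2}\le B<B_*$, the sharp Sobolev
inequality gives \eqref{eq:coer}, so $\Gamma$ still depends only on $\delta$ and $B$.
Up to the end of Subsection \ref{sub:path}, constants depend only on $\delta$ and $\Gamma$.

The forcing in the wave equation of \eqref{eq:R} is real. Thus $h$ does not appear in
\begin{equation}\label{eq:real}
 \partial_t\Re\rho=-|\na|\Im\rho.
\end{equation}

\subsection{Control of the Schr\"odinger flow}

\begin{lemma}\label{lem:lin}
There is $\kappa>0$ with the following property. Let $I=[t_0,t_1]\subset[0,\tau^*)$
with $|I|\le1$, and assume one of the conditions
\begin{enumerate}
\item[(a)] $\|\Re\rho\|_{L^\infty(I,L^2)}+|I|^{1/2}\|\rho\|_{L^\infty(I,L^2)}\le\kappa$;
\item[(b)] $\|\rho\|_{L^\infty(I,H^{1/2})}\le\Lambda$ and $|I|\le\kappa\Lambda^{-4}$
for some $\Lambda\ge1$.
\end{enumerate}
Then $\|z\|_{S^s(I)}\le2\Gamma\|z(t_0)\|_{H^s}$. This bound also holds on all
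sufficiently short subintervals of a given compact subinterval of $[0,\tau^*)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:known}(a) and \eqref{eq:real}, the norm of multiplication by
$\Re\rho$ from $S^s(I)$ to $N^s(I)$ is bounded by a constant times the quantity in
(a). For any $N$, it is also bounded by a constant times
\[
 \|P_{>N}\rho\|_{L^\infty(I,L^2)}+|I|^{1/2}\|P_{\le N}\rho\|_{L^\infty(I,H^1)}.
\]
Under (b) this is $O(\kappa^{1/4})$ for $N\sim\kappa^{-1/2}\Lambda^2$. It is also small
if $N$ is large and then $I$ is short, since $\rho$ is continuous in $L^2$. In each
case Lemma \ref{lem:known}(b) and a Neumann series give a solution of
$(\imu\partial_t+\Delta)u=\Re(v)u$, $u(t_0)=z(t_0)$, with the stated bound.
Solutions are unique in $L^\infty_tL^2_x\cap L^2_tL^4_x$ by the endpoint Strichartz
estimate, because $v$ is the sum of a bounded function and a function which is small in
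$L^\infty(I,L^2)$. Hence $u=z$.
\end{proof}

\subsection{Trilinear estimate for the wave nonlinearity}
Set $|g|_I=\|g\|_{L^\infty(I)}+|I|^{1/2}[g]_{\gamma,I}$. The next proof uses
integration by parts in time, as in the normal form method \cite{BGHN15}. Trading
spatial regularity for temporal regularity of the coefficient is an idea from
\cite[Section 7.2]{HRSZ}.

\begin{lemma}\label{lem:tri}
Let $I$ be a compact interval with $|I|\le1$, and let
$G=\int_Ie^{-\imu t|\na|}|\na|(g|u|^2)\dd t$. Then
\begin{equation}\label{eq:tri}
 \|G_\lambda\|_{L^2}\lesssim\lambda^{4\delta}\min\{\lambda|I|,\lambda^{-1}\}\,
 |g|_I\|u\|_{S^s(I)}^2.
\end{equation}
Consequently, for $\sigma\in\{0,\frac12\}$,
\begin{equation}\label{eq:tri2}
 \|G\|_{H^\sigma}\lesssim|I|^{\frac{1-\sigma}2-2\delta}|g|_I\|u\|_{S^s(I)}^2.
\end{equation}
\end{lemma}

\begin{proof}
Normalize $|g|_I=\|u\|_{S^s(I)}=1$. The embedding $H^s\subset L^{4/(1+\delta)}$ and
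Bernstein's inequality give $\|P_\lambda|u|^2\|_{L^\infty_tL^2_x}\lesssim\lambda^{2\delta}$.
This proves the bound with $\lambda|I|$, and all of \eqref{eq:tri} for $\lambda\le32$.
For $\lambda>32$ it remains to show that
\begin{equation}\label{eq:goal}
 \Big\|\int_Ie^{-\imu t|\na|}P_\lambda(g|u|^2)\dd t\Big\|_{L^2}\lesssim\lambda^{-2+4\delta}.
\end{equation}

Put $u^\lo=P_{\le\lambda/16}u$, $u^\hi=u-u^\lo$, $U=\Delta^{-1}u^\hi$ and
$F=(\imu\partial_t+\Delta)U$. The definition of $S^s$ and Bernstein's inequality yield
\begin{gather*}
 \|u^\hi\|_{L^2_tL^4_x}\lesssim\lambda^{-1+\delta},\qquad
 \|U\|_{L^\infty_tL^2_x\cap L^2_tL^4_x}\lesssim\lambda^{-3+\delta},\qquad
 \|F\|_{L^2_{t,x}}\lesssim\lambda^{-2+\delta},\\
 \|u^\lo\|_{L^\infty_tL^4_x\cap L^2_tL^\infty_x}\lesssim\lambda^\delta,\qquad
 \|u^\lo\|_{L^\infty_{t,x}}+\|\partial_tu^\lo\|_{L^2_tL^4_x}\lesssim\lambda^{1+\delta}.
\end{gather*}
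We have $P_\lambda|u^\lo|^2=0$ and
$\||u^\hi|^2\|_{L^1_tL^2_x}\lesssim\lambda^{-2+2\delta}$. So we only need to treat
$gu^\hi\overline{u^\lo}$; the argument for $g\overline{u^\hi}u^\lo$ is the same.

Extend $g$ by constants outside $I$, and let $\tilde g$ be its mollification at the
scale $\lambda^{-2}$. Then
\[
 \|\tilde g\|_{L^\infty}\le1,\qquad
 \|g-\tilde g\|_{L^2(I)}\lesssim\lambda^{-1+2\delta},\qquad
 \|\tilde g'\|_{L^2(I)}\lesssim\lambda^{1+2\delta}.
\]
Since $u^\hi=F-\imu\partial_tU$, we can write
\[
 gu^\hi\overline{u^\lo}=(g-\tilde g)u^\hi\overline{u^\lo}+\tilde gF\overline{u^\lo}
 +\imu\tilde g'U\overline{u^\lo}+\imu\tilde gU\partial_t\overline{u^\lo}
 -\imu\partial_t\big(\tilde gU\overline{u^\lo}\big).
\]
The first four terms are $O(\lambda^{-2+4\delta})$ in $L^1_tL^2_x$. Indeed, we use
H\"older's inequality in the form $L^2_t\cdot L^2_tL^4_x\cdot L^\infty_tL^4_x$ for the
first and third, $L^2_{t,x}\cdot L^2_tL^\infty_x$ for the second, and
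$L^2_tL^4_x\cdot L^2_tL^4_x$ for the fourth. After integration by parts, the last term
contributes at most a constant times
\[
 \|U\|_{L^\infty_tL^2_x}\|u^\lo\|_{L^\infty_{t,x}}
 +\lambda\|U\|_{L^2_tL^4_x}\|u^\lo\|_{L^2_tL^4_x}\lesssim\lambda^{-2+2\delta}.
\]
This proves \eqref{eq:goal}. Summing \eqref{eq:tri} separately over
$\lambda\le|I|^{-1/2}$ and $\lambda>|I|^{-1/2}$ gives \eqref{eq:tri2}.
\end{proof}

Applied on short intervals, the last two lemmas show that
$\rho\in C([0,\tau^*),H^{1/2})$.

\subsection{A pathwise scattering criterion}\label{sub:path}

\begin{proposition}\label{prop:path}
There is $c_0=c_0(\delta,\Gamma)$ such that the following holds for $c\ge c_0$. Let
$(z,v)$ solve \eqref{eq:R} with a real coefficient $g$ in place of $h$. Suppose that
$\|z(0)\|_{H^1}\le1$ and that, for some $A\le c^{2-12\delta}$,
\begin{equation}\label{eq:g}
 \|g\|_{L^\infty([t,\infty))}+c^{-2\gamma}[g]_{\gamma,[t,\infty)}\le Ae^{-\delta c^2t}
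 \qquad\text{for all }t\ge0.
\end{equation}
Then the solution is global and scatters. Moreover, with $T_c=c^{-2+\delta}$,
\[
 \sup_{t\ge0}\|\rho(t)\|_{L^2}\le Ac^{-1+6\delta},\qquad
 \sup_{t\le T_c}\|z(t)\|_{H^s}\lesssim1.
\]
\end{proposition}

\begin{proof}
{\bf $\bullet$ Short times.} Let $I=[0,t]$ with $t\le T_c$ and $t<\tau^*$. Then
$|g|_I\le A$, because $T_c^{1/2}\le c^{-2\gamma}$. Suppose that
\[
 f(t):=\|\Re\rho\|_{L^\infty(I,L^2)}+T_c^{1/2}\|\rho\|_{L^\infty(I,L^2)}\le\kappa.
\]
Lemma \ref{lem:lin}(a) gives $\|z\|_{S^s(I)}\lesssim1$. By Lemma \ref{lem:tri} we
then have, on $I$,
\begin{equation}\label{eq:short}
 \|\rho_\lambda\|_{L^2}\lesssim A\lambda^{-1+4\delta},\qquad
 \|\rho\|_{L^2}\lesssim AT_c^{\frac12-2\delta}\le Ac^{-1+5\delta},\qquad
 \|\rho\|_{H^{1/2}}\lesssim A.
\end{equation}
Integrating \eqref{eq:real} improves the first bound to
$\|\Re\rho_\lambda\|_{L^2}\lesssim A\lambda^{4\delta}\min\{T_c,\lambda^{-1}\}$. Therefore
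$f(t)\lesssim AT_c^{1-4\delta}\le c^{-3\delta}$. The function $f$ is continuous and
$f(0)=0$. So for large $c$ these bounds hold on all of $[0,T_c]\cap[0,\tau^*)$.

\smallskip
{\bf $\bullet$ Polynomial growth.} Suppose now that $t_1<\tau^*$ and
\begin{equation}\label{eq:boot}
 \|\rho(t)\|_{H^{1/2}}\le c^2\qquad\text{for }t\le t_1.
\end{equation}
For $t\le t_1$ let $y(t)=\sup_{[0,t]}\|z\|_{H^1}^2$. If $I\subset[0,t]$ has length at
most $\kappa c^{-8}$, then Lemma \ref{lem:lin}(b), interpolation and $\|z\|_{L^2}\le1$
give $\|z\|_{S^s(I)}^2\lesssim y(t)^{1-\delta}$. Split $m=\Im V+\Im\rho$. For the first
part we use \eqref{eq:tri2} with $g=1$, and for the second the product estimate
$\||z|^2\|_{L^1_tH^{1/2}_x}\lesssim\|z\|_{L^2_tW^{1/2,4}_x}^2\lesssim\|z\|_{S^s}^2$. We obtain
\[
 \Big|\int_I\langle m,|\na||z|^2\rangle\dd t'\Big|
 \le\|Y_0\|_{L^2}\Big\|\int_Ie^{-\imu t'|\na|}|\na||z|^2\dd t'\Big\|_{L^2}
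   +c^2\||z|^2\|_{L^1(I,H^{1/2})}
 \lesssim c^2y(t)^{1-\delta}.
\]
Summing over $O((1+t)c^8)$ such intervals, we deduce from \eqref{eq:K} that
$K(z,n)\le C+C(1+t)c^{10}y(t)^{1-\delta}$ on $[0,t]$. On the other hand,
\[
 \Big|\int\Re\rho\,|z|^2\Big|\le\|\rho\|_{L^{8/3}}\|z\|_{L^{16/5}}^2
 \lesssim c^2\|z\|_{H^1}^{3/2},
\]
so \eqref{eq:coer} gives $K(z,n)\ge(2\Gamma)^{-1}\|z\|_{H^1}^2-Cc^8$. Hence
\begin{equation}\label{eq:poly}
 y(t)\lesssim\big((1+t)c^{10}\big)^{1/\delta}\qquad\text{for }t\le t_1.
\end{equation}

\smallskip
{\bf $\bullet$ Closing the bootstrap.} Let $I=[t,t']\subset[0,t_1]$ with
$|I|\le\kappa c^{-8}$. We combine \eqref{eq:tri2}, \eqref{eq:g} and \eqref{eq:poly} with
$\||z|^2\|_{L^2_tH^{1/2}_x}\lesssim\|z\|_{L^\infty_tH^1_x}\|z\|_{S^s}$ to get
\begin{equation}\label{eq:incr}
 |I|^{-\frac18}\big\|e^{-\imu t'|\na|}\rho(t')-e^{-\imu t|\na|}\rho(t)\big\|_{H^{1/2}}
 +\big\|g|\na||z|^2\big\|_{L^2(I,H^{-1/2})}
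 \lesssim Ae^{-\delta c^2t}\big((1+t)c^{10}\big)^{1/\delta}.
\end{equation}
The sum of the right-hand side over $t=T_c+j\kappa c^{-8}$, $j\ge0$, is at most
$CAc^{8+10/\delta}e^{-\delta c^\delta}$, which is below $A/c$ for large $c$. Together
with \eqref{eq:short}, this gives $\|\rho\|_{H^{1/2}}\le CA\le c^2/2$ and
$\|\rho\|_{L^2}\le Ac^{-1+6\delta}$ on $[0,t_1]$. By continuity, \eqref{eq:boot} and
its consequences hold for every $t_1<\tau^*$.

\smallskip
{\bf $\bullet$ Global existence and scattering.} Whether or not $\tau^*$ is finite,
\eqref{eq:incr} shows that $e^{-\imu t|\na|}\rho(t)$ has a limit $\rho_+$ in $H^{1/2}$
as $t\uparrow\tau^*$, and that $(\imu\partial_t+|\na|)v\in L^2([0,\tau^*),H^{-1/2})$.
By \eqref{eq:Y},
\[
 \|v-e^{\imu t|\na|}(Y_0+\rho_+)\|_{\Y([t_1,\tau^*))}\longrightarrow0
 \qquad\text{as }t_1\uparrow\tau^*.
\]
Lemma \ref{lem:known}(c), with $Y_0+\rho_+$ in place of $Y_0$, shows that
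$e^{-\imu t\Delta}z(t)$ converges in $H^1$ as $t\uparrow\tau^*$. This excludes
$\tau^*<\infty$ and proves scattering.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rate}}
We may assume $X_0\ne0$. We divide $z$ by $\|X_0\|_{H^1}$, which replaces $h$ by
$g=\|X_0\|_{H^1}^2h$. By Brownian scaling, $H(t):=h(t/c^2)$ has the law of
$e^{-2\beta(t)-2t}$. Condition \eqref{eq:g} holds with $A=\|X_0\|_{H^1}^2\Xi$, where
\[
 \Xi:=\sup_{t\ge0}e^{\delta t}\big(\|H\|_{L^\infty([t,\infty))}+[H]_{\gamma,[t,\infty)}\big)
 \lesssim\sup_{k\in\mathbb N_0}e^{\delta k}\|H\|_{C^\gamma([k,k+1])}.
\]

\smallskip
\noindent{\bf Proof of (i).} The process $H(k+\cdot)/H(k)$ is an independent
copy of $H$, and $\|H\|_{C^\gamma([0,1])}$ has all moments. For $p=1-\delta$ we have
$\mathbb EH(k)^p=e^{-2p\delta k}$. Hence
$\mathbb E\Xi^p\lesssim\sum_ke^{-p\delta k}<\infty$, and Markov's inequality gives
\begin{equation}\label{eq:markov}
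 \PP(A>c^{1+\theta-12\delta})\lesssim(1+\|X_0\|_{H^1}^2)\,c^{-1-\theta+14\delta}.
\end{equation}
Outside this event Proposition \ref{prop:path} yields $\cR_c\le c^\theta$ for
$c\ge c_0$. Choosing $14\delta\le\ve$ proves \eqref{eq:tail}, the range $c<c_0$ being
absorbed in $C$. The constant depends on $Y_0$ only through $\Gamma$.

\smallskip
\noindent{\bf Proof of (ii).} Let $0\le\chi\in C_c^\infty(\{|x|<\frac12\})$ equal
one near the origin, and let
\[
 X_0(x)=\frac{\chi(x)}{|x|\log(1/|x|)}\in H^1(\R^4).
\]
Assume $18\delta<1-\theta$ and let $c$ be large. We work on the event
$\{A\le c^{2-12\delta}\}$, and set $\lambda=c^{1-2\delta}$ and
$\chi^\lambda=\chi(\lambda\,\cdot)$. Multiplication by $\na\chi$ maps $\dot H^s$ into
$H^s\subset\dot H^{1-s}$. By scaling and Proposition \ref{prop:path}, for $t\le T_c$,
\[
 \Big|\frac{\mathrm d}{\mathrm dt}\int\chi^\lambda|z|^2\Big|
 =2\Big|\int\na\chi^\lambda\cdot\Im(\bar z\na z)\Big|
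 \lesssim\lambda^{2\delta}\|z\|_{\dot H^s}^2\lesssim\lambda^{2\delta}.
\]
Initially $\int\chi^\lambda|z|^2\gtrsim(\lambda\log\lambda)^{-2}$. This lower bound
persists on $[0,T_c]$, since $T_c\lambda^{2\delta}\le c^{-\delta}\lambda^{-2}$.
Testing the equation $\partial_t\Im\rho=|\na|(\Re\rho+g|z|^2)$ with
$|\na|^{-1}\chi^\lambda$, we find
\[
 (\lambda\log\lambda)^{-2}\int_0^{T_c}g\dd t
 \lesssim\cR_c\big(\||\na|^{-1}\chi^\lambda\|_{L^2}+T_c\|\chi^\lambda\|_{L^2}\big)
 \lesssim\cR_c\lambda^{-3}.
\]
Thus $\cR_c\ge c^{-1-3\delta}\int_0^{c^\delta}H\dd t$.

Let $\sigma$ be the first time at which $H$ equals $x:=2c^{1+\theta+3\delta}$. Since $H$
is a continuous positive martingale with $H(0)=1$ and limit zero,
$\PP(\sigma<\infty)=1/x$. By the strong Markov property, the event
$\{\sigma<\infty,\ \int_\sigma^{\sigma+1}H\ge x\}$ has probability $p_0/x$, where
$p_0=\PP(\int_0^1H\ge1)>0$. If in addition $A\le c^{2-12\delta}$, then
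$e^{\delta\sigma}\le\Xi\lesssim c^2$. So $\sigma+1\le c^\delta$, and hence
$\cR_c>c^\theta$. By \eqref{eq:markov} with $\theta=1$,
\[
 \PP(\cR_c>c^\theta)\ge p_0/x-Cc^{-2+14\delta}\ge c^{-1-\theta-4\delta}.
\]
As $\delta$ is arbitrarily small, this and (i) prove (ii).

\smallskip
\noindent{\bf Proof of (iii).} By the laws of the iterated logarithm and the
Borel--Cantelli lemma, almost surely there is $C_\omega$ such that for all $t>0$,
\[
 \beta(t)^2\le C_\omega t\log\log(3+t+t^{-1}),\qquad
 [\beta]_{\gamma,[t,t+1]}\le C_\omega(1+t).
\]
For $t\le c^{-4}$ the first bound gives $c|\beta(t)|\lesssim_\omega1$. For $t\ge c^{-4}$
we use it together with $2c|\beta(t)|\le c^2t+\beta(t)^2/t$. Hence
$H(t)\lesssim_\omega(\log c)^{C_\omega}e^{-t/2}$ for all $t\ge0$ and $c\ge2$. The second
bound gives $[\log H]_{\gamma,[k,k+1]}\lesssim_\omega c^{2\delta}(1+k)$. Therefore
$\Xi\lesssim_\omega c^{3\delta}$. For any data and all large $c$, Proposition
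\ref{prop:path} now gives scattering and $\cR_c=O(c^{-1+9\delta})$. \qed

\section{Blow-up above the ground state wave mass}\label{sec:blow}

In this section the data and the noise are radial, and $r=|x|$. We put
\[
 M=\|X\|_{L^2}^2,\qquad D=\tfrac12\|\na X\|_{L^2}^2+\tfrac34\|Y\|_{L^2}^2,\qquad
 D_*=\tfrac54B_*^2>1.
\]
The energy is below that of the ground state exactly when $\frac52E<D_*$. The following
standard variational fact is included for completeness.

\begin{lemma}\label{lem:var}
If $\frac52E<D_*$, then $\|Y\|_{L^2}\ne B_*$. If in addition $\|Y\|_{L^2}>B_*$, then $D>D_*$.
\end{lemma}

\begin{proof}
With $\nu=\|Y\|_{L^2}$, the sharp Sobolev inequality gives
$\frac12B_*^2>E\ge(1-\nu/B_*)\|\na X\|_{L^2}^2+\frac12\nu^2$. This excludes $\nu=B_*$.
For $\nu>B_*$ it gives $\|\na X\|_{L^2}^2>\frac12B_*(\nu+B_*)>B_*^2$.
\end{proof}

\subsection{Localized virial inequality}
Let $\Phi=-|\na|^{-1}m\in\dot H^1$. The wave equation becomes
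\[
 \partial_t\Phi=-n-|X|^2,\qquad\dd n=-\Delta\Phi\dd t+\sum_k\psi_k\dd\tilde\beta_k.
\]
Fix a smooth function $a_1$ with $0\le a_1'\le1$, which equals $r$ for $r\le1$ and is
constant for $r\ge2$. For $\ell>0$ set $a(r)=\ell a_1(r/\ell)$, $b=3a/(2r)$ and
\[
 \cV_\ell=\int a\Im(\bar X\partial_rX)+n(a\partial_r\Phi+b\Phi)\dd x.
\]
Since $a\le2\ell$, Hardy's inequality gives
\begin{equation}\label{eq:V}
 |\cV_\ell|\lesssim\ell(M+D).
\end{equation}

\begin{lemma}\label{lem:vir}
On $[0,\tau^*)$ we have $\dd\cV_\ell=d_\ell\dd t+\dd\fm_\ell$, where
\begin{equation}\label{eq:vir}
 d_\ell\le\tfrac52E-D+Ce_\ell,\qquad
 e_\ell:=\int_{r>\ell}|n||X|^2+\frac{\ell}{r^3}\big(|X|^2+\Phi^2\big)\dd x.
\end{equation}
Here $\fm_\ell$ is a continuous local martingale with $\fm_\ell(0)=0$. It satisfies
$\dd\langle\fm_\ell\rangle\lesssim\fs^2\ell^2(M^2+D)\dd t$ under (C), and
$\dd\langle\fm_\ell\rangle\lesssim c^2\ell^2MD\dd t$ under (N).
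\end{lemma}

\begin{proof}
The vector field $ax/r$ has divergence $a'+2b$. After integration by parts, the drifts of
$\int a\Im(\bar X\partial_rX)$, $\int an\partial_r\Phi$ and $\int bn\Phi$ are, in this order,
\begin{gather*}
 \int2a'|\na X|^2-\tfrac12\Delta(a'+2b)|X|^2+(a'+2b)n|X|^2+an\partial_r|X|^2,\\
 \int\tfrac12(a'+2b)n^2+\tfrac12(a'-2b)|\na\Phi|^2-an\partial_r|X|^2,\\
 \int b\big(|\na\Phi|^2-n^2-n|X|^2\big)-\tfrac12(\Delta b)\Phi^2.
\end{gather*}
There are no further It\^o terms. Indeed, $\Phi$ has no martingale part. Under (C)
the substitution $X\mapsto e^{\imu\phi_k\beta_k}X$ changes the first functional by a term
linear in $\beta_k$. Under (N) that functional is the martingale $h$ times a function of
finite variation.

To justify these identities, apply It\^o's formula to $P_{\le j}(X,Y)$ and let
$j\to\infty$. The quadratic terms are continuous on $H^1\times L^2$. The cubic terms
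converge because, by \eqref{eq:reg}, locally in time $nX\in L^2_tL^{8/5}_x$,
$X\in L^2_tW^{1,8/3}_x$ and $|X|^2\in L^1_tH^1_x$.

The sum of the three drifts is
\[
 d_\ell=\int a'\big(2|\na X|^2+\tfrac12n^2+\tfrac12|\na\Phi|^2\big)+(a'+b)n|X|^2
 -\tfrac12\Delta(a'+2b)|X|^2-\tfrac12(\Delta b)\Phi^2.
\]
We have $a'\le1$. The coefficient $a'+b$ is bounded and equals $\frac52$ for $r\le\ell$.
Both Laplacians vanish for $r\le\ell$ and are $O(\ell r^{-3})$. Now \eqref{eq:vir} follows from
\[
 2\|\na X\|_{L^2}^2+\tfrac12\|Y\|_{L^2}^2+\tfrac52\int n|X|^2=\tfrac52E-D.
\]
Finally, under (C),
\[
 \dd\fm_\ell=\sum_k\big(\langle a\partial_r\phi_k,|X|^2\rangle\dd\beta_k
 +\langle\psi_k,a\partial_r\Phi+b\Phi\rangle\dd\tilde\beta_k\big),
\]
while under (N), $\dd\fm_\ell=-2\Im\phi\,\big(\int a\Im(\bar X\partial_rX)\big)\dd\beta$.
The bounds on $\langle\fm_\ell\rangle$ follow from the Cauchy--Schwarz and Hardy inequalities.
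\end{proof}

To estimate $e_\ell$, let
$\cT(t)=\sum_k\int_0^te^{\imu(t-t')|\na|}\psi_k\dd\tilde\beta_k(t')$ and
\[
 \omega(\ell):=\sup_{t\in\R}\int_{r>\ell}\frac\ell{r^3}
 \big||\na|^{-1}e^{\imu t|\na|}Y(0)\big|^2\dd x.
\]
By Hardy's inequality, $\omega(\ell)\lesssim\|Y(0)\|_{L^2}^2$. Also
$\omega(\ell)\le\ell^{-2}\|Y(0)\|_{\dot H^{-1}}^2$. By density, therefore,
$\omega(\ell)\to0$ as $\ell\to\infty$ for every $Y(0)\in L^2$.

\begin{lemma}\label{lem:err}
Let $0<\eta<1$ and suppose that $M\le\bar M$ on $[0,t]$. Then, at time $t$,
\[
 e_\ell\le\eta\big(D+\|Y(0)\|_{L^2}^2\big)+C\big(\omega(\ell)+\|\cT\|_{L^2}^2\big)
 +C_\eta\Big(\frac{\bar M}{\ell^2}+\frac{\bar M^3+t^2\bar M^2}{\ell^6}\Big).
\]
\end{lemma}

\begin{proof}
The radial Sobolev inequality $r^3|X|^2\lesssim\|X\|_{L^2}\|\na X\|_{L^2}$ gives
$\int_{r>\ell}|n||X|^2\lesssim D^{3/4}(M^3\ell^{-6})^{1/4}$. The second term of
$e_\ell$ is at most $M\ell^{-2}$. For the third, write
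\[
 \Phi=-|\na|^{-1}\Im\big(e^{\imu t|\na|}Y(0)+\cT\big)+\Psi,\qquad
 \Psi=-\int_0^t\cos((t-t')|\na|)|X(t')|^2\dd t'.
\]
The first part contributes $O(\omega(\ell)+\|\cT\|_{L^2}^2)$. Since
$|\widehat\Psi|\lesssim t\bar M$, splitting at frequency $N$ gives
$\|\Psi\|_{L^2}^2\lesssim N^4t^2\bar M^2+N^{-2}\|\na\Psi\|_{L^2}^2$. Optimizing in $N$, we get
\[
 \ell^{-2}\|\Psi\|_{L^2}^2\lesssim(t^2\bar M^2\ell^{-6})^{1/3}
 \big(D+\|Y(0)\|_{L^2}^2+\|\cT\|_{L^2}^2\big)^{2/3}.
\]
Young's inequality completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:blow}}
Constants may now depend on $(X_0,Y_0)$, but not on $\lambda$ or on the noise. The
rescaling of the data preserves $E(0)$, $D(0)$ and $\|Y(0)\|_{L^2}$, and it gives
$M(0)\lesssim\lambda^{-2}$. From now on $\omega$ is the function associated with $Y_0$.
The one associated with $\lambda^2Y_0(\lambda\,\cdot)$ is then $\omega(\lambda\,\cdot)$.
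Choose $\delta_0\in(0,\frac12)$ with $\frac52E(0)\le(1-2\delta_0)D_*$, and define
\[
 J(t)=\int_0^tD(t'/\lambda)\dd t'.
\]
We shall fix a large dyadic number $R$, then set $T=R^2$, and finally fix a small $\kappa>0$.

Let $\mathcal A$ be the event whose probability is to be estimated in (i) or (ii). Let
$\mathcal G\subset\mathcal A$ be the event on which, for all $t\le T$ and all
$\ell\in2^{\mathbb Z}$ with $\ell\le R$,
\begin{equation}\label{eq:good}
\begin{gathered}
 M(t/\lambda)\le2M(0),\qquad\|\cT(t/\lambda)\|_{L^2}^2\le\kappa,\\
 E(t/\lambda)\le E(0)+\kappa(1+J(t)),\qquad
 \lambda|\fm_{\ell/\lambda}(t/\lambda)|\le\kappa(1+J(t)).
\end{gathered}
\end{equation}
Without noise, $\mathcal G=\mathcal A$. We show that $\mathcal A\setminus\mathcal G$ has
small probability and that $\mathcal G$ is empty, up to a null set.

\smallskip
{\bf $\bullet$ Control of the noise terms.} Put $\vartheta=\fs^2/\lambda$ under (C) and
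$\vartheta=c^2/\lambda$ under (N). In this step constants may also depend on $R$, $\kappa$
and $L$. We claim that
\begin{equation}\label{eq:prob}
 \PP(\mathcal A\setminus\mathcal G)\le Ce^{-1/(C\vartheta)}.
\end{equation}
We may assume that $\vartheta$ is small. The first two conditions in \eqref{eq:good} fail
with probability at most $Ce^{-1/(C\vartheta)}$ by Gaussian maximal inequalities. Indeed,
$M/M(0)$ equals $1$ or $h$, and $e^{-\imu t|\na|}\cT(t)$ is an $L^2$-valued Gaussian
martingale with second moment at most $\fs^2t$.

For the other two conditions, let $\fm$ be a continuous local martingale with $\fm(0)=0$ and
$\langle\fm\rangle\le\sigma(1+J)$. The maximal inequality for the supermartingales
$\exp(\pm\alpha\fm-\alpha^2\langle\fm\rangle/2)$, with $\alpha=\kappa/(2\sigma)$, gives
\begin{equation}\label{eq:mart}
 \PP\big(|\fm(t)|>\tfrac\kappa2(1+J(t))\text{ for some }t\big)\le2e^{-\kappa^2/(8\sigma)}.
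\end{equation}
Stop all processes at the rescaled time $T$, or when $M$ exceeds $2M(0)$. By Lemma
\ref{lem:vir}, \eqref{eq:mart} applies to $\lambda\fm_{\ell/\lambda}(\cdot/\lambda)$ with
$\sigma=C\vartheta\ell^2$. The resulting bounds are summable over dyadic $\ell\le R$.

Under (C), \eqref{eq:EC} shows that $E(\cdot/\lambda)$ has total drift at most
$C\vartheta\le\kappa/2$. Its martingale part satisfies the hypothesis of \eqref{eq:mart}
with $\sigma=C\vartheta$, where we use
$|\langle\psi_k,|X|^2\rangle|\le\|\psi_k\|_{L^4}\|X\|_{L^2}\|X\|_{L^4}$. Under (N), stop
also when $\|Y\|_{L^2}$ exceeds $L$ or $|E-E(0)|$ reaches $\kappa$. By \eqref{eq:K} the
stopped energy is a martingale with quadratic variation at most $C\vartheta$, and we apply
\eqref{eq:mart} with $J$ replaced by $0$. This proves \eqref{eq:prob}.

\smallskip
{\bf $\bullet$ Control of the energy.} From now on we work on $\mathcal G$. Assume that
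$\frac52\kappa(1+D_*T)\le\delta_0D_*$. We claim that for $t\le T$,
\begin{equation}\label{eq:EJ}
 J(t)\ge D_*t,\qquad\frac52\int_0^tE(t'/\lambda)\dd t'\le(1-\delta_0)J(t).
\end{equation}
If $J(t)\le D_*T$, then $\frac52E\le(1-\delta_0)D_*$ on $[0,t/\lambda]$. Lemma
\ref{lem:var} and continuity give $\|Y\|_{L^2}>B_*$ and $D>D_*$ on this interval, and
\eqref{eq:EJ} follows. If $J(t)>D_*T$, the first bound is trivial. Moreover,
$\frac52\kappa T(1+J(t))\le\delta_0J(t)$, so the left-hand side of the second bound is at most
$(1-2\delta_0)D_*T+\delta_0J(t)\le(1-\delta_0)J(t)$.

\smallskip
{\bf $\bullet$ A family of differential inequalities.} Integrate the identity of Lemma
\ref{lem:vir}, with radius $\ell/\lambda$, over $[0,t/\lambda]$ and multiply by $\lambda$.
By \eqref{eq:V}, \eqref{eq:good} and \eqref{eq:EJ},
\[
 \delta_0J(t)\le C\ell(1+J'(t))+\kappa(1+J(t))+C\int_0^te_{\ell/\lambda}(t'/\lambda)\dd t'.
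\]
Since $M\lesssim\lambda^{-2}$, Lemma \ref{lem:err} gives
\[
 e_{\ell/\lambda}(t'/\lambda)\le\eta J'(t')+C(\eta+\kappa+\omega(\ell))
 +C_\eta(\ell^{-2}+T^2\ell^{-6}).
\]
As $t\le J(t)$, the terms of order $(\eta+\kappa)(t+J(t))$ can be absorbed once $\eta$ and
$\kappa$ are small in terms of the data. We obtain
\begin{equation}\label{eq:ODE}
 J(t)\le C_1\ell J'(t)+C_1\big(1+\ell+t(\omega(\ell)+\ell^{-2}+T^2\ell^{-6})\big)
\end{equation}
for all $t\le T$ and all dyadic $\ell\le R$. The constant $C_1$ depends only on the data,
and not on $R$ or $\kappa$.

\smallskip
{\bf $\bullet$ Choice of the radius.} First take $\ell=R$. Recall that $T=R^2$ and
$\omega(R)\to0$. If $R$ is large and $t\ge T/4$, the second term in \eqref{eq:ODE} is at
most $D_*t/2\le J(t)/2$. Hence $J'\ge J/(2C_1R)$ on $[T/4,T]$. Since $J(T/4)\ge1$,
\[
 J(t)\ge e^{R/(8C_1)}\qquad\text{for }t\in[T/2,T].
\]
For each such $t$, now take the dyadic $\ell$ with
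$\frac12J(t)^{-1/7}<\ell\le J(t)^{-1/7}$. As $\omega$ is bounded, the second term in
\eqref{eq:ODE} is at most $CR^6J(t)^{6/7}$. This is below $J(t)/2$ if $R$ is large. Thus
\[
 J'\ge\frac{J^{8/7}}{2C_1},\qquad\text{that is,}\qquad
 (J^{-1/7})'\le-\frac1{14C_1}\qquad\text{on }[T/2,T].
\]
Since $0<J^{-1/7}\le1$ on this interval, we have a contradiction once $T>28C_1$. So
$\mathcal G$ is a null set, and the theorem follows from \eqref{eq:prob}. \qed

\subsection{Proof of Corollary \ref{cor:thr}}
For $B<B_*$, apply \eqref{eq:tail} with $\theta=-\ve$. Let $B>B_*$ and choose $\alpha>1$
with $\alpha^2B_*<B$. Since $\|\na W\|_{L^2}=B_*$,
\[
 e_Z(\alpha W,-\alpha^2W^2)=\tfrac14(2\alpha^2-\alpha^4)B_*^2<\tfrac14B_*^2.
\]
Take $Y_0=-\alpha^2W^2$ and a radial $X_0\in C_c^\infty$ close to $\alpha W$ in $\dot H^1$.
Then \eqref{eq:above} holds, and for large $\lambda$ both components of the rescaled data have
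norm at most $B$. If $\cR_c\le L$, then the solution is global and
$\sup_t\|Y(t)\|_{L^2}\le B+L$. By Theorem \ref{thm:blow}(ii), the probability of this
tends to zero as $\lambda\to\infty$. \qed

\end{document}
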